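\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\BB}{\mathbb B}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
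\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\git}{/\!\!/}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\lau}[1]{(\!(#1)\!)}

\title[Zariski dense representations]{On Zariski dense representations\\ of groups of deficiency at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a group with at least two more generators than relators has a
Zariski dense representation into every connected complex semisimple group, and
hence has infinitely many finite simple quotients of every untwisted Lie type.
We prove analogues for pro-$p$ groups and Lie algebras, and obtain Galois
representations with large image which ramify at only some of the primes above
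$p$. The main new tool is a local Lefschetz theorem for the complement of the
null cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a finitely generated group, let
$b_i(\Gamma):=\dim_{\QQ}H_i(\Gamma,\QQ)$, and let $G$ be a connected semisimple
algebraic group over $\CC$. If $\Gamma$ has a presentation with $n$ generators
and $r$ relators then $b_1(\Gamma)-b_2(\Gamma)\ge n-r$. We say that $\Gamma$ has
\emph{deficiency at least two} if one can arrange that $n-r\ge 2$. In this case
every irreducible component of $\Hom(\Gamma,G)$ has dimension at least
$2\dim G$. The problem we address is whether any of these representations has
Zariski dense image. We show that the answer is always yes, whatever the
relators are and whatever the type of $G$ is.

\begin{thm}[Theorem \ref{discrete}]\label{intro_discrete}
If $b_1(\Gamma)\ge b_2(\Gamma)+2$, in particular if $\Gamma$ has deficiency at
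least two, then the trivial representation $\Gamma\rightarrow G$ is a limit of
representations with Zariski dense image. These are dense in an irreducible
component of $\Hom(\Gamma,G)$ of dimension at least
$(b_1(\Gamma)-b_2(\Gamma))\dim G$.
\end{thm}

The group $\ZZ^2$ shows that the constant $2$ is optimal. The theorem cannot be
proved by comparing dimensions. For example, if $r=n-2$ and the relators lie in
the second derived subgroup of the free group, then the reducible
representations into $\SL_2$ form a variety of dimension $2n+1$, whereas the
lower bound for the dimension of a component is only $6$.

The earlier results known to us concern subgroups of finite index, special
families of groups, or random presentations. By the theorem of Baumslag--Pride
\cite{BP}, a group of deficiency at least two has a subgroup of finite index which
maps onto a non-abelian free group. This gives Zariski dense representations of
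the subgroup, but not of $\Gamma$. If $\Gamma$ is the fundamental group of a
finite $2$-complex with $b_2=0$, then the existence of Zariski dense
representations follows from a theorem of Fr{\o}yshov \cite{Fro}, based on the
degree formula of Gerstenhaber--Rothaus \cite{GR}. If $b_2=1$ and the cup product
is non-zero, he finds representations into $\SO(3)$ whose image is not contained
in a torus. Zariski dense representations of surface groups, Fuchsian groups and
triangle groups are studied by Kim--Pansu \cite{KP}, Larsen--Lubotzky \cite{LL}
and Larsen--Lubotzky--Marion \cite{LLM1, LLM2}. For these groups Poincar\'e
duality provides smooth points of $\Hom(\Gamma,G)$, at which one can compute.
Random presentations are treated, under the generalised Riemann hypothesis, in
work of Becker--Breuillard--Varj\'u, see the survey \cite[Section 5]{BG}.

\subsection{Finite simple quotients}
If $\Phi$ is a connected Dynkin diagram, we write $\Phi(q)$ for the untwisted
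finite simple group of type $\Phi$ over $\FF_q$. Combining Theorem
\ref{intro_discrete} with a criterion proved in \cite{LLM1} we obtain:

\begin{cor}[Corollary \ref{saturated}]\label{intro_simple}
Let $\Gamma$ be finitely presented with $b_1(\Gamma)\ge b_2(\Gamma)+2$. For every
$\Phi$ there are integers $p_0$ and $e$ such that $\Gamma$ maps onto
$\Phi(p^{ek})$ for all primes $p>p_0$ and all $k\ge1$. For a set of primes $p$ of
positive density, $\Gamma$ maps onto $\Phi(p^k)$ for all $k\ge 1$.
\end{cor}

For example, every one-relator group on at least three generators maps onto
$E_8(p)$ for infinitely many primes $p$. Our argument gives no bound for $p_0$ or
$e$.

\subsection{Pro-$p$ groups and Galois representations}
Let $p$ be any prime, let $L$ be a finite extension of $\QQ_p$, and let $G$ now be
a connected semisimple group over $L$.

\begin{thm}[Theorem \ref{pro_p}]\label{intro_pro_p}
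Let $\Gamma$ be a pro-$p$ group with $n$ generators and $r\le n-2$ relations. Then
there are a finite extension $L'$ of $L$ and a continuous representation
$\Gamma\rightarrow G(L')$ with Zariski dense image.
\end{thm}

\begin{cor}[Corollary \ref{galois}]\label{intro_galois}
Let $F$ be a number field with $r_1$ real and $r_2$ complex places, and let $S$ be
a set of places above $p$ such that $\sum_{v\in S}[F_v:\QQ_p]>r_1+r_2$. Then for
some finite extension $L'$ of $L$ there is a continuous representation
$\mathrm{Gal}(\overline F/F)\rightarrow G(L')$ with Zariski dense image, which is
unramified at all finite places outside $S$.
\end{cor}

Greenberg \cite{Gre} and Maire \cite{Mai} construct Galois representations with
large image starting from free pro-$p$ Galois groups. Their representations have
open image in $\GL_N(\ZZ_p)$, whereas we do not control $L'$. On the other hand, we
need no freeness, and $S$ need not contain all the places above $p$. For example,
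if $F$ is totally complex of degree at least $4$ and $F_v=\QQ_p$, then the
representation can be taken to be unramified at $v$.

\subsection{Equations in Lie algebras}
All of the above is deduced from one statement. Let $\widehat{\mathcal L}_n$ be
the completion, with respect to the degree, of the free Lie algebra over $\CC$ on
$X_1,\ldots,X_n$. We call its elements \emph{Lie series}.

\begin{thm}[Theorem \ref{formal}]\label{intro_formal}
Let $\fg$ be a complex semisimple Lie algebra and let
$f_1,\ldots,f_r\in\widehat{\mathcal L}_n$ with $r\le n-2$. Then the equations
$f_1=\ldots=f_r=0$ have a solution $x_1,\ldots,x_n\in t\fg\br t$ which generates
the $\CC\lau t$-Lie algebra $\fg\lau t$.
\end{thm}

In particular, a complex Lie algebra with $n$ generators and at most $n-2$
relations maps onto every complex semisimple Lie algebra (Corollary \ref{lie}).

\subsection{Outline of the proof}
We may assume that $\fg$ is simple of rank $\ell$, that $n\ge3$, and that the $f_j$
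have no linear terms. Artin approximation allows us to replace the $f_j$ by
convergent equations. Let $X\subseteq\fg^n$ be their zero set and let
$\NN\subset\fg^n$ be the null cone. The central result of the paper is:

\begin{thm}[Theorem \ref{lefschetz}]\label{intro_lefschetz}
Near the origin, the reduced mod $2$ cohomology of $X\setminus\NN$ vanishes in
degrees at most $3\ell-2$.
\end{thm}

We have no control over the codimension of $X\cap\NN$ in $X$, so this does not
follow from the usual local Lefschetz theorem. Instead we resolve the constant
sheaf on $\NN$ in terms of the nilradicals $\fu$ of parabolic subalgebras. Braden's
theorem \cite{Bra} converts cohomology with supports in $\fu^n$ into cohomology
with supports at the origin of $X\cap(\fp^-)^n$, where $\fp^-$ is the opposite
parabolic. On $(\fp^-)^n$ the equations take values in $[\fp^-,\fp^-]$, so there
are few of them, and the usual theorem applies.

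If $\fg$ is of type $C_\ell$, $G_2$, $F_4$, $E_7$ or $E_8$, then the principal
$\fsl_2$ is a maximal subalgebra, a fact which is also the starting point of
\cite{LLM1}. If $X$ had no generating point, then $X\setminus\NN$ would be the
union of two closed subsets, one of which comes from this $\fsl_2$. A square root of
the Killing form defines a double cover of their intersection, and
Mayer--Vietoris turns it into a class in degree $2$ which contradicts Theorem
\ref{intro_lefschetz}.

In the remaining types $\fg$ can be reached from $\fso_3$ through a chain of
symmetric pairs defined by commuting involutions. We show by induction along the
chain that an equivariant Euler class does not vanish on the set of generating
tuples. This is an argument of Borsuk--Ulam type, in the spirit of
Fadell--Husseini \cite{FH} and Crabb \cite{Cra}.

\subsection{Overview by section}
In Section \ref{sec_tuples} we collect facts about generating tuples and define the
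systems of equations that we work with. In Section \ref{sec_lefschetz} we prove
Theorem \ref{intro_lefschetz}. In Section \ref{sec_principal} we apply it to the
Lie algebras with a maximal $\fsl_2$. In Section \ref{sec_euler}, which is
independent of the previous two, we treat the other simple Lie algebras. In Section
\ref{sec_formal} we prove Theorem \ref{intro_formal}. In Section \ref{sec_groups}
we deduce the results on groups.

\subsection{Notation}
In Sections \ref{sec_tuples}--\ref{sec_formal} we let $\fg$ be a non-zero complex
semisimple Lie algebra, $\ell$ its rank, $\kappa$ its Killing form and $G$ its
adjoint group. We let $V:=\fg^n$ and let $\pi:V\rightarrow V\git G$ be the quotient
map for the diagonal action. The null cone is
$\NN=\NN_{\fg}:=\pi^{-1}(\pi(0))$. By the Hilbert--Mumford criterion it consists of
the tuples whose entries lie in the nilradical of a common Borel subalgebra. We write
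$\langle x\rangle$ for the subalgebra generated by the entries of $x\in V$, and let
$$U_{\fg}:=\{x\in V:\langle x\rangle=\fg\},\qquad A:=\CC[V]^{\Aut(\fg)}.$$
The set $U_\fg$ is Zariski open and stable under scaling.

Unless we say otherwise, the topology is the classical one. Cohomology is sheaf
cohomology with coefficients in $\Lambda:=\FF_2$, and functors on sheaves are
derived. If $T$ is a closed subset of a space then $\Lambda_T$ is the constant
sheaf on $T$ extended by zero. We fix a Hermitian norm on $V$ and let
$B_\varepsilon$ be the open ball of radius $\varepsilon$ about $0$. For
$T\subseteq V$ we let
$$H^j_{\loc}(T):=\varinjlim_{\varepsilon\to0}H^j(T\cap B_\varepsilon).$$

\section{Generating tuples}\label{sec_tuples}

In this section we describe the complement of $U_\fg$ near the tuples which
generate a maximal semisimple subalgebra.

\begin{lem}\label{stable}
If $\langle x\rangle$ has zero centraliser and is not contained in a proper
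parabolic subalgebra, then $\pi^{-1}(\pi(x))=G\cdot x$. Moreover,
$V\setminus U_\fg$ is the common zero set of finitely many homogeneous elements
$\phi_1,\ldots,\phi_m\in A$ of positive degree.
\end{lem}

\begin{proof}
If $G\cdot x$ were not closed then $\lim_{t\to0}\lambda(t)x$ would exist for some
non-trivial cocharacter $\lambda$, and $\langle x\rangle$ would lie in the
corresponding parabolic. Thus $G\cdot x$ is closed, and so it lies in the closure of
every orbit in $\pi^{-1}(\pi(x))$. Since it has dimension $\dim G$, there is no
other such orbit.

In particular, if $x\in U_\fg$ then $\Aut(\fg)\cdot x$ and $V\setminus U_\fg$ are
disjoint closed $\Aut(\fg)$-stable subvarieties. Hence some element of $A$ vanishes
on $V\setminus U_\fg$ but not at $x$. We take the $\phi_k$ to be homogeneous
generators of the ideal of $V\setminus U_\fg$ in $A$.
\end{proof}

\begin{lem}\label{neighbourhood}
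Let $\fh\subset\fg$ be a semisimple subalgebra, which is maximal among proper
subalgebras and is not an ideal. Let $Z:=G\cdot U_\fh$. Then the following hold:
\begin{enumerate}
\item $U_\fg\cup Z$ is open in $V$, and $Z$ is a closed submanifold of it;
\item the normal space to $Z$ at $x\in U_\fh$ is the cokernel of the injective map
$$\fg/\fh\rightarrow(\fg/\fh)^n,\qquad \xi\mapsto([\xi,x_1],\ldots,[\xi,x_n]).$$
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that a sequence $x^{(k)}\in V\setminus U_\fg$ converges to $x\in U_\fh$.
After passing to a subsequence we may assume that the subalgebras
$\langle x^{(k)}\rangle$ converge in a Grassmannian. The limit is a proper
subalgebra containing $\fh$, and hence is equal to $\fh$. By Richardson's rigidity
theorem \cite{Ric}, the vanishing of $H^1(\fh,\fg/\fh)$ implies that the $G$-orbit
of $\fh$ is open in the variety of subalgebras of dimension $\dim\fh$. Thus
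$x^{(k)}\in Z$ for large $k$. This shows that $U_\fg\cup Z$ is open. It is
constructible, and hence Zariski open, and $Z$ is a closed subvariety of it.

Let $N$ be the normaliser of $\fh$ in $G$. Our assumptions imply that
$\Lie N=\fh$. The map $x\mapsto\langle x\rangle$ is a $G$-equivariant morphism
$Z\rightarrow G/N$ with fibre $U_\fh$. Hence $Z\cong G\times^NU_\fh$ is smooth,
with tangent space $\fh^n+[\fg,x]$ at $x\in U_\fh$. The kernel of the map in (2)
is $\Lie N/\fh=0$.
\end{proof}

\begin{defi}\label{defi_system}
A \emph{system of $r$ equations} on $V$ is a tuple $f=(f_1,\ldots,f_r)$ of finite
sums $f_j=\sum_ia_{ji}w_i$, where the $w_i$ are Lie polynomials in
$X_1,\ldots,X_n$ without linear terms, and the $a_{ji}$ lie in the henselisation of
the local ring of $V\git G$ at $\pi(0)$. It is \emph{symmetric} if the $a_{ji}$ come
from the henselisation of $A$ at the origin.
\end{defi}

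The $a_{ji}$ are holomorphic functions on an open neighbourhood $\Omega$ of
$\pi(0)$, so $f$ defines a $G$-equivariant holomorphic map from
$V_\Omega:=\pi^{-1}(\Omega)$ to $\fg^r$. We denote its zero set by $X$. Since the
$w_i$ have no linear terms,
\begin{equation}\label{derived}
f_j(x)\in[\langle x\rangle,\langle x\rangle],\qquad\forall x\in V_\Omega.
\end{equation}
In particular, $X$ contains every tuple in $V_\Omega$ with commuting entries. If
$\fh\subseteq\fg$ is a semisimple subalgebra then $f$ restricts to a system of $r$
equations on $\fh^n$, with zero set $X\cap\fh^n$.

\section{The complement of the null cone}\label{sec_lefschetz}

The goal of this section is to prove the following result.

\begin{thm}\label{lefschetz}
Let $n\ge3$ and let $X$ be the zero set of a system of $r\le n-2$ equations on $V$.
Then $H^0_\loc(X\setminus\NN)=\Lambda$ and $H^j_\loc(X\setminus\NN)=0$ for
$0<j\le 3\ell-2$.
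\end{thm}

Let $\Delta$ be the set of simple roots and let $\mathcal B$ be the variety of Borel
subalgebras of $\fg$. For $I\subseteq\Delta$ let $\mathcal P_I$ be the variety of
parabolic subalgebras of type $I$, so that $\mathcal P_\emptyset=\mathcal B$ and
$\mathcal P_\Delta=\{\fg\}$. If $\fb\in\mathcal B$ then we let
$\fp_I(\fb)\in\mathcal P_I$ be the parabolic containing $\fb$, we let $\fu_I(\fb)$
be its nilradical, and we let $\fn(\fb):=\fu_\emptyset(\fb)$. Let
$u_I:=\dim\fu_I(\fb)=\dim\mathcal P_I$, and let $s_I$ be the dimension of the
derived subalgebra of a Levi factor of $\fp_I(\fb)$. Then $s_I\ge 3|I|$, and for
$\fp\in\mathcal P_I$ we have
\begin{equation}\label{dims}
\dim[\fp,\fp]=u_I+s_I,\qquad\dim\fp=u_I+s_I+\ell-|I|.
\end{equation}
Let $\widetilde\NN_I\subseteq\mathcal P_I\times V$ be the vector bundle over
$\mathcal P_I$ of pairs $(\fp,x)$ such that the entries of $x$ lie in the nilradical
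of $\fp$. The projection $\mu_I:\widetilde\NN_I\rightarrow V$ is proper, with image
contained in $\NN$.

\subsection{A resolution of the null cone}
We glue the spaces $\widetilde\NN_I$ together using the cone over the topological
Tits building. For $t\in[0,1]^\Delta$ let
$$J(t):=\{\alpha:t_\alpha=0\}\subseteq I(t):=\{\alpha:t_\alpha<1\}.$$
Let $\BB$ be the quotient of $\mathcal B\times[0,1]^\Delta$ which identifies
$(\fb,t)$ with $(\fb',t)$ whenever $\fp_{J(t)}(\fb)=\fp_{J(t)}(\fb')$. This
equivalence relation is closed, so $\BB$ is a compact Hausdorff space. Let
$$\mathcal T:=\{([\fb,t],x)\in\BB\times V: x\in\fu_{I(t)}(\fb)^n\}.$$
The condition is well defined because $J(t)\subseteq I(t)$. It is closed because
$I(t)$ can only decrease when $t$ tends to a limit, and then $\fu_{I(t)}(\fb)$
increases. Hence the projection $\nu:\mathcal T\rightarrow V$ is proper. Its image
is $\NN$. The proof of the next lemma adapts the standard proof of the
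Solomon--Tits theorem \cite{Sol}.

\begin{lem}\label{acyclic}
If $x\in\NN$ then $\nu^{-1}(x)$ has the cohomology of a point.
\end{lem}

\begin{proof}
We regard $C:=\nu^{-1}(x)$ as a closed subset of $\BB$. Choose $\fb_0\in\mathcal B$
with $x\in\fn(\fb_0)^n$, and a maximal torus in the corresponding Borel subgroup
$B_0$. Every $\fb\in\mathcal B$ has the form $\Ad(b\dot w)\fb_0$, where $b\in B_0$
and $\dot w$ represents a unique element $w$ of the Weyl group. Let $d(\fb)$ be the
length of $w$ and let $D(\fb):=\{\alpha\in\Delta:w\alpha<0\}$. This set is
non-empty if $d(\fb)>0$. Since $w$ sends every positive root in the span of
$D(\fb)$ to a negative root, we have
\begin{equation}\label{descent}
\fn(\fb_0)\cap\fn(\fb)\subseteq\fu_{D(\fb)}(\fb).
\end{equation}

Let $\BB_k$ be the image in $\BB$ of the compact set
$\{\fb:d(\fb)\le k\}\times[0,1]^\Delta$, and let $\BB_{-1}:=\emptyset$. Among the
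Borel subalgebras of a given parabolic of type $J$ there is a unique one at which
$d$ is minimal, and it is characterised by $D(\fb)\cap J=\emptyset$. It follows that
the quotient map restricts to a homeomorphism
$$\{(\fb,t):d(\fb)=k,\ J(t)\cap D(\fb)=\emptyset\}
\overset{\cong}{\longrightarrow}\BB_k\setminus\BB_{k-1}.$$
We obtain a continuous map $C\cap(\BB_k\setminus\BB_{k-1})\rightarrow\mathcal B$.
If $d(\fb)=k$ then its fibre at $\fb$ is $C_\fb\setminus C'_\fb$, where
$$C_\fb:=\{t:x\in\fu_{I(t)}(\fb)^n\},\qquad
C'_\fb:=\{t\in C_\fb:t_\alpha=0\text{ for some }\alpha\in D(\fb)\}.$$
Both sets are compact, and $C_\fb$ is stable under increasing the coordinates of
$t$. In particular, $C\cap\BB_0=C_{\fb_0}$ contracts to the point $(1,\ldots,1)$.

Suppose that $k>0$ and that $C_\fb$ is non-empty. Then $x\in\fn(\fb)^n$, and
\eqref{descent} implies that $C_\fb$ contains the face
$\{t:t_\alpha=1\text{ for all }\alpha\notin D(\fb)\}\cong[0,1]^{D(\fb)}$. By
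increasing the coordinates outside $D(\fb)$ to $1$, we deformation retract the pair
$(C_\fb,C'_\fb)$ onto the pair consisting of this cube and the union of its facets
through the vertex $0$. Both of these are contractible. Hence
$H^*_c(C_\fb\setminus C'_\fb)=0$ for all $\fb$ with $d(\fb)=k$, and proper base
change gives $H^*_c(C\cap(\BB_k\setminus\BB_{k-1}))=0$ for all $k>0$. Thus
$H^*(C)=H^*(C\cap\BB_0)=\Lambda$.
\end{proof}

\begin{prop}\label{resolution}
In the derived category of sheaves on $V$, the sheaf $\Lambda_\NN$ is an iterated
extension of the complexes $\mu_{I*}\Lambda[-s_I]$, for $I\subseteq\Delta$.
\end{prop}

\begin{proof}
Lemma \ref{acyclic} and proper base change give $\Lambda_\NN\cong\nu_!\Lambda$.
Let $\BB^I\subseteq\BB$ and $\mathcal T^I\subseteq\mathcal T$ be the loci where
$I(t)=I$. The loci where $|I(t)|\le k$ form a closed filtration of $\mathcal T$,
whose successive differences are the topological disjoint unions of the
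$\mathcal T^I$ with $|I|=k$. Hence $\nu_!\Lambda$ is an iterated extension of the
complexes $(\nu|_{\mathcal T^I})_!\Lambda$.

Sending $[\fb,t]$ to $\fp_I(\fb)$ defines a map $\BB^I\rightarrow\mathcal P_I$, and
$\mathcal T^I=\BB^I\times_{\mathcal P_I}\widetilde\NN_I$. By the Thom isomorphism it
is enough to show that $\BB^I$ is a real vector bundle of rank $s_I$ over
$\mathcal P_I$. Let $K$ be a maximal compact subgroup of $G$, fix
$\fb\in\mathcal B$, and let $K_J$ be the stabiliser of $\fp_J(\fb)$ in $K$, so that
$\mathcal P_J=K/K_J$ for all $J$. Let $\mathfrak k$ be the derived subalgebra of
$\Lie K_I$; it has real dimension $s_I$. If $I(t)=I$ then let
$\xi(t)\in i(\mathfrak k\cap\Lie K_\emptyset)$ be the element such that
$\alpha(\xi(t))=t_\alpha/(1-t_\alpha)$ for all $\alpha\in I$. The elements $\xi(t)$
form a closed Weyl chamber, so every $K_I$-orbit in $i\mathfrak k$ contains exactly
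one of them, and the stabiliser of $\xi(t)$ in $K_I$ is $K_{J(t)}$. Therefore
$[\Ad(g)\fb,t]\mapsto[g,\xi(t)]$, for $g\in K$, is a proper continuous bijection
$\BB^I\rightarrow K\times^{K_I}i\mathfrak k$ over $\mathcal P_I$, and hence a
homeomorphism.
\end{proof}

\subsection{Cohomology with supports in a nilradical}
For the rest of the section we are in the setting of Theorem \ref{lefschetz}, and we
let $\mathcal F:=\Lambda_X$, which is a sheaf on $V_\Omega$. We will use two known
results.

The first is the local Lefschetz theorem of Hamm \cite{Ham}: if $(Y,0)$ is an
analytic germ cut out in $(\CC^a,0)$ by $b$ equations, then
\begin{equation}\label{hamm}
H^j_{\{0\}}(Y)=0,\qquad\forall j<a-b.
\end{equation}
No assumption on $\dim Y$ is needed. (For algebraic germs, which suffice for us, this
also follows by applying \cite[Corollaire 4.1.10]{BBD} $b$ times, which shows that
$\Lambda_Y[a-b]$ lies in non-negative perverse degrees.)

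The second is Braden's theorem \cite[Theorem 1 and Section 3]{Bra}. Let
$\CC^\times$ act on a smooth affine variety $M$ with fixed locus $M^0$, attracting
locus $M^+$ and repelling locus $M^-$. Let $g_\pm:M^\pm\rightarrow M$ and
$e_\pm:M^0\rightarrow M^\pm$ be the inclusions, and let $q_+:M^+\rightarrow M^0$ be
the limit map. Then for every equivariant constructible complex $\mathcal G$ on $M$
we have
\begin{equation}\label{braden}
q_{+*}g_+^!\mathcal G\cong e_+^*g_+^!\mathcal G\cong e_-^!g_-^*\mathcal G.
\end{equation}
The first isomorphism is an instance of the contraction principle
$q_{+*}\cong e_+^*$, which holds for all equivariant constructible complexes on $M^+$.

\begin{lem}\label{nilradical}
Let $\fu$ be the nilradical of $\fp\in\mathcal P_I$ and let
$i:\fu^n\rightarrow V_\Omega$ be the inclusion. Then the stalk
$(i^!\mathcal F)_0$ has no cohomology in degrees less than
$2u_I+2s_I+3(\ell-|I|)$.
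\end{lem}

\begin{proof}
Choose an affine \'etale neighbourhood $(S,s)$ of $\pi(0)$ in $V\git G$ on which the
coefficients of the system are regular functions. Then $M:=V\times_{V\git G}S$ is a
smooth affine $G$-variety, and the system cuts out a closed $G$-stable subvariety
$X'$ of $M$. Near $o:=(0,s)$ the map $M\rightarrow V$ is an isomorphism of complex
manifolds which identifies $X'$ with $X$.

Choose a cocharacter $\lambda$ of $G$ such that $\fu$ is the sum of the positive
weight spaces in $\fg$. Let $\fl$ be the zero weight space and let $\fp^-$ be the
sum of the non-positive weight spaces. For the action of $\lambda$ on $M$, the loci
$M^0$, $M^+$ and $M^-$ are the preimages of $\fl^n$, $\fp^n$ and $(\fp^-)^n$. The
fibre of $q_+$ at $o$ is $\fu^n\times\{s\}$; let $i'$ be its inclusion into $M$. We
apply \eqref{braden} to $\mathcal G=\Lambda_{X'}$ and take costalks at $o$. Using
base change on the left hand side we obtain
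$$R\Gamma(\fu^n,i'^{!}\Lambda_{X'})\cong R\Gamma_{\{o\}}(X'\cap M^-,\Lambda).$$
Since $\lambda$ contracts $\fu^n$ to the origin, the left hand side is the stalk of
$i'^!\Lambda_{X'}$ at $o$. Thus
$$H^j((i^!\mathcal F)_0)\cong H^j_{\{0\}}(X\cap(\fp^-)^n).$$
By \eqref{derived}, $X\cap(\fp^-)^n$ is cut out in $(\fp^-)^n$ near the origin by
$r\dim[\fp^-,\fp^-]$ equations. Since $n-r\ge2$ and $n\ge3$, it follows from
\eqref{dims} that
$$n\dim\fp^--r\dim[\fp^-,\fp^-]\ge 2(u_I+s_I)+3(\ell-|I|),$$
and we conclude using \eqref{hamm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lefschetz}]
Since $0\in X$ we have $H^*_\loc(X)=\Lambda$. By the long exact sequence of
cohomology with supports it is enough to show that the stalk at $0$ of
$R\mathcal Hom(\Lambda_\NN,\mathcal F)$ has no cohomology in degrees less than
$3\ell$. By Proposition \ref{resolution} it is enough to show the same for
$$R\mathcal Hom(\mu_{I*}\Lambda[-s_I],\mathcal F)\cong\mu_{I*}\mu_I^!\mathcal F[s_I].$$
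As $\mu_I$ is proper, the stalk of this complex at $0$ is the cohomology of the
restriction of $\mu_I^!\mathcal F[s_I]$ to the zero section
$\mathcal P_I\subseteq\widetilde\NN_I$.

The map $\mu_I$ is the composition of the closed embedding
$\iota:\widetilde\NN_I\rightarrow\mathcal P_I\times V_\Omega$ with the smooth
projection to $V_\Omega$. Hence
$\mu_I^!\mathcal F\cong\iota^!\Lambda_{\mathcal P_I\times X}[2u_I]$. Fix
$\fp\in\mathcal P_I$ with nilradical $\fu$, and let $\gamma:O\rightarrow G$ be a
section of the orbit map $G\rightarrow\mathcal P_I$ on a neighbourhood $O$ of $\fp$.
The automorphism $(\mathfrak q,x)\mapsto(\mathfrak q,\gamma(\mathfrak q)x)$ of
$O\times V_\Omega$ preserves $O\times X$ and maps $O\times\fu^n$ onto
$\widetilde\NN_I|_O$. Thus the stalk of $\mu_I^!\mathcal F[s_I]$ at $(\fp,0)$ is
isomorphic to $(i^!\mathcal F)_0[2u_I+s_I]$. By Lemma \ref{nilradical} its
cohomology lies in degrees at least
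$$s_I+3(\ell-|I|)\ge3\ell.$$
This holds for every $\fp$, and so the same bound holds for the cohomology over
$\mathcal P_I$.
\end{proof}

\section{Lie algebras with a maximal $\fsl_2$}\label{sec_principal}

In this section we apply Theorem \ref{lefschetz} twice: to $\fg$ in degree $2$, and
to a subalgebra isomorphic to $\fsl_2$ in degree $1$.

\begin{prop}\label{principal}
Let $\fg$ be simple of rank at least $2$, and suppose that it has a maximal proper
subalgebra $\fh\cong\fsl_2$. Let $n\ge3$ and let $X$ be the zero set of a system of
$r\le n-2$ equations on $V$. Then $0$ lies in the closure of $X\cap U_\fg$.
\end{prop}

\begin{proof}
We first observe that $\NN_\fg\cap\fh^n=\NN_\fh$. Indeed, the entries of a tuple in
$\NN_\fg\cap\fh^n$ span a space of nilpotent elements of $\fsl_2$, which has
dimension at most $1$, and the other inclusion is clear. Hence the restrictions to
$\fh^n$ of the homogeneous $G$-invariants of positive degree have only the origin as
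a common zero in $\fh^n\git\SL_2$. This implies that the morphism
$\fh^n\git\SL_2\rightarrow V\git G$ is finite (a special case of a theorem of
Vinberg \cite{Vin}), and so $\pi(\fh^n)$ is closed.

Suppose that $X\cap U_\fg\cap B_\varepsilon=\emptyset$ for some $\varepsilon>0$ with
$B_\varepsilon\subseteq V_\Omega$. Let $Z:=G\cdot U_\fh$ and let
$$T:=(X\cap B_\varepsilon)\setminus\NN,\qquad
T_1:=T\cap\pi^{-1}(\pi(\fh^n)),\qquad T_2:=T\setminus Z.$$
Then $T=T_1\cup T_2$ and $T_1$ is closed in $T$. Since $T$ does not meet $U_\fg$, we
have $T_2=T\setminus(U_\fg\cup Z)$, which is closed in $T$ by Lemma
\ref{neighbourhood}.

Let $Q(x):=(\kappa(x_i,x_j))_{i,j}$; this symmetric matrix depends only on $\pi(x)$.
We claim that $Q(x)$ has rank exactly $1$ if $x\in T_1\cap T_2$. Choose
$y\in\fh^n$ with $\pi(y)=\pi(x)$. Maximality of $\fh$ implies that it has zero
centraliser and lies in no proper parabolic. So if $y\in U_\fh$ then
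$x\in G\cdot y\subseteq Z$ by Lemma \ref{stable}, which is not the case. Thus the
entries of $y$ lie in a Borel subalgebra of $\fh$, and we may write
$y_i=c_ih+d_ie$, where $(e,h,e')$ is an $\fsl_2$-triple in $\fh$. Then
$Q(x)=\kappa(h,h)(c_ic_j)_{i,j}$ and $\kappa(h,h)\neq0$. The $c_i$ are not all
zero, since otherwise $y$, and hence $x$, would lie in $\NN$. This proves the claim.

By the claim, $\{(x,c)\in(T_1\cap T_2)\times\CC^n:Q(x)=(c_ic_j)_{i,j}\}$ is an
unramified double cover of $T_1\cap T_2$. Let $\eta\in H^1_\loc(T_1\cap T_2)$ be its
class. Since $\ell\ge2$, Theorem \ref{lefschetz} gives $H^2_\loc(T)=0$. The
Mayer--Vietoris sequence for the closed cover $T=T_1\cup T_2$ then shows that $\eta$
is the sum of the restrictions of classes $\eta_1\in H^1_\loc(T_1)$ and
$\eta_2\in H^1_\loc(T_2)$.

Consider the subsets
$$R_1:=T\cap\fh^n,\qquad
R_2:=\{(\xi,0,\ldots,0)\in B_\varepsilon:\xi\in\fg\text{ is not nilpotent}\}.$$
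We have $R_1\subseteq T_1$, and $R_2\subseteq T_2$ by \eqref{derived}. Theorem
\ref{lefschetz}, applied to the restriction of the system to $\fh^n$, gives
$H^1_\loc(R_1)=0$. The nilpotent cone has complex codimension $\ell\ge2$ in $\fg$,
so its complement in a ball is simply connected, and $H^1_\loc(R_2)=0$. Hence
$\eta_1$ and $\eta_2$, and therefore $\eta$, restrict to zero in
$H^1_\loc(R_1\cap R_2)$.

However, $R_1\cap R_2$ is the set of small $\xi\in\fh$ with $\kappa(\xi,\xi)\neq0$,
and the double cover is given there by $c_1^2=\kappa(\xi,\xi)$. It has non-trivial
monodromy around every smooth point of the quadric cone $\kappa(\xi,\xi)=0$ in
$\fh$. There are such points arbitrarily close to $0$, so we have a contradiction.
\end{proof}

\begin{cor}\label{types_one}
The conclusion of Proposition \ref{principal} holds if $\fg$ is of type $C_\ell$
with $\ell\ge2$, $G_2$, $F_4$, $E_7$ or $E_8$.
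\end{cor}

\begin{proof}
In these types the principal $\fsl_2$ is a maximal proper subalgebra by Dynkin
\cite{Dyn1, Dyn2}; see also \cite[proof of Proposition 3.1]{LLM2}.
\end{proof}

\section{Euler classes}\label{sec_euler}

In this section we treat the types $A_\ell$, $B_\ell$, $D_\ell$ and $E_6$. We fix
$n\ge3$. Let $E$ be a finite elementary abelian $2$-group, and let $H^*_E$ denote
Borel equivariant cohomology. If $\mathcal E$ is a real or complex $E$-equivariant
vector bundle, or a representation of $E$, we let $e(\mathcal E)$ be the top
equivariant Stiefel--Whitney class of the underlying real bundle. We will use two
standard facts.

\begin{itemize}
\item[(E1)] Let $i:Z\rightarrow Y$ be a closed equivariant embedding of manifolds
with normal bundle $\mathcal E$. A class in $H^*_E(Y)$ which vanishes on
$Y\setminus Z$ has the form $i_*\beta$. Moreover, $i^*i_*\beta=e(\mathcal E)\beta$,
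and $\alpha\cdot i_*\beta=i_*(i^*\alpha\cdot\beta)$ for all $\alpha\in H^*_E(Y)$.
\item[(E2)] Suppose that $E=E'\times\langle\sigma\rangle$, where $\sigma\neq1$ acts
trivially on $Y$. Then $H^*_E(Y)=H^*_{E'}(Y)[s]$, where $s$ is the class of the
character with kernel $E'$. If $\sigma$ acts by $-1$ on an equivariant bundle
$\mathcal E$ of real rank $k$, then $e(\mathcal E)$ is a monic polynomial in $s$ of
degree $k$.
\end{itemize}

\begin{defi}
An action of $E$ on $\fg$ by automorphisms is \emph{essential} if
$e(\fg)^{n-2}\neq0$ in $H^*_E(U_\fg)$.
\end{defi}

\begin{lem}\label{essential_zero}
Suppose that $\fg$ admits an essential action. If $X$ is the zero set of a symmetric
system of $r\le n-2$ equations on $V$, then $0$ lies in the closure of
$X\cap U_\fg$.
\end{lem}

\begin{proof}
We may assume that the norm is $E$-invariant and, after adding zero equations, that
$r=n-2$. If $X\cap U_\fg\cap B_\varepsilon=\emptyset$ for some small $\varepsilon$,
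then the system is a nowhere vanishing $E$-equivariant map
$U_\fg\cap B_\varepsilon\rightarrow\fg^{n-2}$. Thus $e(\fg)^{n-2}$ vanishes on
$U_\fg\cap B_\varepsilon$. Since $U_\fg$ is stable under scaling, the inclusion of
this set into $U_\fg$ is an equivariant homotopy equivalence, and we have a
contradiction.
\end{proof}

\begin{lem}\label{so3}
The action on $\fg=\fso_3$ of the group $E\cong(\ZZ/2)^2$ of diagonal matrices in
$\SO(3)$ is essential.
\end{lem}

\begin{proof}
Let $v_1,v_2,v_3$ be a basis of $\fso_3(\RR)$ consisting of eigenvectors for $E$.
We have $H^*_E(\mathrm{pt})=\Lambda[a,b]$, where the characters of $v_1,v_2,v_3$
correspond to $a$, $b$, $a+b$. Let $\omega:=e(\fso_3(\RR))=ab(a+b)$, so that
$e(\fg)=\omega^2$. We write $x\in V=\CC^n\otimes\fg$ as $\sum_iy_i\otimes v_i$ with
$y_i\in\CC^n$. Let $W\subset V$ be the open set where $y_1\neq0$ and $y_2,y_3$ do
not both lie in $\CC y_1$.

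Let $Y:=(\CC^n\otimes v_1)\setminus\{0\}$, so that
$H^*_E(Y)=\Lambda[a,b]/(a^{2n})$. Let $\mathcal E$ be the vector bundle on $Y$ with
fibres $(\CC^n/\CC y_1)\otimes(\CC v_2\oplus\CC v_3)$. Then $W$ is a bundle of affine
spaces over the complement of the zero section in $\mathcal E$. Hence the kernel of
$H^*_E(Y)\rightarrow H^*_E(W)$ is generated by $e(\mathcal E)$. The involution
fixing $v_1$ acts trivially on $Y$ and by $-1$ on $\mathcal E$, so by (E2) the class
$e(\mathcal E)$ is monic of degree $4n-4$ in $b$. The class $\omega^{2n-3}$ has
degree $4n-6$ in $b$, with leading coefficient $a^{2n-3}\neq0$. Therefore
\begin{equation}\label{omega}
\omega^{2n-3}\neq0\quad\text{in }H^*_E(W).
\end{equation}

The entries of a tuple in $W$ span a subspace of $\fg$ of dimension at least $2$.
Hence $Z:=W\setminus U_\fg$ consists of the tuples in $W$ whose entries span a Borel
subalgebra. It is a closed submanifold of $W$, and it maps equivariantly to
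$\mathcal B$. As an $\SO(3)$-space $\mathcal B$ is isomorphic to the unit sphere in
$\fso_3(\RR)$, and so $\omega|_Z=0$. If $e(\fg)^{n-2}=\omega^{2n-4}$ vanished on
$U_\fg$, then by (E1) we would have $\omega^{2n-4}=i_*\beta$ in $H^*_E(W)$ for some
$\beta\in H^*_E(Z)$. This would give $\omega^{2n-3}=i_*(\omega|_Z\cdot\beta)=0$,
contradicting \eqref{omega}.
\end{proof}

\begin{prop}\label{step}
Let $E=E'\times\langle\sigma\rangle$ act on $\fg$. Suppose that $\fh:=\fg^\sigma$ is
semisimple and that $\fg/\fh$ is a non-trivial irreducible representation of $\fh$.
If the action of $E'$ on $\fh$ is essential, then so is the action of $E$ on $\fg$.
\end{prop}

\begin{proof}
The assumptions imply that $\fh$ is maximal and is not an ideal, so Lemma
\ref{neighbourhood} applies. The submanifold $Z=G\cdot U_\fh$ of $U_\fg\cup Z$ is
$E$-stable. Let $\mathcal E$ be the restriction of its normal bundle to $U_\fh$. If
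$e(\fg)^{n-2}$ vanishes on $U_\fg$, then (E1) implies that $e(\mathcal E)$ divides
$e(\fg)^{n-2}$ in $H^*_E(U_\fh)=H^*_{E'}(U_\fh)[s]$.

Let $k>0$ be the real dimension of $\fg/\fh$. By Lemma \ref{neighbourhood} (2) the
bundle $\mathcal E$ has real rank $(n-1)k$, and $\sigma$ acts on it by $-1$. So
$e(\mathcal E)$ is monic of degree $(n-1)k$ in $s$ by (E2). On the other hand,
$$e(\fg)^{n-2}=e(\fh)^{n-2}e(\fg/\fh)^{n-2}$$
has degree $(n-2)k$ in $s$, with leading coefficient $e(\fh)^{n-2}$, which is
non-zero in $H^*_{E'}(U_\fh)$. A monic polynomial cannot divide a non-zero
polynomial of smaller degree.
\end{proof}

\begin{cor}\label{types_two}
Every simple Lie algebra of type $A_\ell$, $B_\ell$, $D_\ell$ or $E_6$ admits an
essential action.
\end{cor}

\begin{proof}
Let $\Sigma_N:=\{\diag(1,\pm1,\ldots,\pm1)\}\subset\GL_N$ act by conjugation. Its
action on $\fso_N$ is essential for $N=3$ by Lemma \ref{so3}. For $N\ge4$ it is
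essential by induction: we apply Proposition \ref{step} with
$\sigma=\diag(1,\ldots,1,-1)$, so that $\fh=\fso_{N-1}$ and $\fg/\fh=\CC^{N-1}$.
This covers the types $A_1$, $B_\ell$ and $D_\ell$.

For $\fg=\fsl_N$ with $N\ge3$ we take $E'=\Sigma_N$ and $\sigma(\xi)=-\xi^{t}$. Then
$\fh=\fso_N$, and $\fg/\fh$ is the irreducible representation on symmetric matrices
of trace zero.

It remains to treat $E_6$. Let $\Sigma\subset\Aut(\fsp_4)=\PSp_4$ correspond to
$\Sigma_5$ under an isomorphism $\fsp_4\cong\fso_5$. The tensor product of a
symplectic space $\CC^4$ and the standard orthogonal space $\CC^2$ gives a
homomorphism $\PSp_4\times\PO_2\rightarrow\PSp_8$. The matrices
$\sigma_1=\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$ and
$\sigma_2=\bigl(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\bigr)$ commute in
$\PO_2$. The Chevalley involution $\sigma_3$ of $\mathfrak e_6$ has fixed subalgebra
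$\fsp_8$, and $\mathfrak e_6/\fsp_8$ is the irreducible summand of dimension $42$ in
$\bigwedge^4\CC^8$. The centre of $\Sp_8$ acts trivially on this representation, so
$\PSp_8$ acts on $\mathfrak e_6$ and commutes with $\sigma_3$. We obtain an action of
$\Sigma\times\langle\sigma_1\rangle\times\langle\sigma_2\rangle\times\langle\sigma_3\rangle$
on $\mathfrak e_6$, and a chain
$$\fsp_4\subset\fsp_4\oplus\fsp_4\subset\fsp_8\subset\mathfrak e_6,$$
in which the $i$-th term is the fixed subalgebra of $\sigma_i$ in the next one. The
successive quotients are the adjoint representation of $\fsp_4$, the representation
$\CC^4\boxtimes\CC^4$, and the representation of dimension $42$. They are non-trivial
and irreducible, so we may apply Proposition \ref{step} three times.
\end{proof}

\section{Formal solutions}\label{sec_formal}

Corollary \ref{types_one}, Corollary \ref{types_two} and Lemma
\ref{essential_zero} together cover all simple Lie algebras, and give:

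\begin{prop}\label{convergent}
Let $\fg$ be simple, let $n\ge3$, and let $X$ be the zero set of a symmetric system
of $r\le n-2$ equations on $V$. Then $0$ lies in the closure of $X\cap U_\fg$.
\end{prop}

In this section we pass from these systems to Lie series. An \emph{arc} is an element
of $(t\fg\br t)^n$. It is \emph{generating} if its entries generate $\fg\lau t$ over
$\CC\lau t$. This is equivalent to $\phi_k(x)\neq0$ for some $k$, with $\phi_k$ as in
Lemma \ref{stable}. We will use curve selection in the following form. Let $R$ be a
complete local noetherian $\CC$-algebra with residue field $\CC$, and let $\phi$ be a
non-nilpotent element of its maximal ideal. Then there is a local $\CC$-algebra
homomorphism $R\rightarrow\CC\br t$ which does not kill $\phi$. It is obtained by
normalising $R/\mathfrak q$, where $\mathfrak q$ is maximal among the primes not
containing $\phi$.

\begin{thm}\label{formal}
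Let $\fg$ be semisimple and let $f_1,\ldots,f_r\in\widehat{\mathcal L}_n$ with
$r\le n-2$. Then there is a generating arc $x$ such that
$f_1(x)=\ldots=f_r(x)=0$.
\end{thm}

\begin{proof}
We first remove the linear terms. The $\CC\br t$-subalgebra of $\fg\br t$ generated
by an arc $x$ is $t$-adically closed, so it contains the value at $x$ of every Lie
series. Hence continuous automorphisms of $\widehat{\mathcal L}_n$ take generating
arcs to generating arcs. If some $f_j$ has a non-zero linear term, then after
applying such an automorphism we may assume that $f_j=X_n$. Setting $X_n=0$ decreases
both $n$ and $r$ by one. We may therefore assume that no $f_j$ has a linear term. If
$n=2$ then $r=0$, and we take $x=ty$ with $y\in U_\fg$, which is non-empty by a
theorem of Kuranishi \cite{Kur}. So we may assume that $n\ge3$.

Suppose that $\fg$ is simple and that there is no generating solution. We regard
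$f_j$ as an $\Aut(\fg)$-invariant element of $\CC\br V\otimes\fg$, where $\CC\br V$
is the completion of $\CC[V]$ at the origin. By curve selection every $\phi_k$ is
nilpotent modulo the ideal generated by the coordinates of the $f_j$. Thus there are
$N\ge1$ and $g_{kj}\in\CC\br V\otimes\fg$ such that
$$\phi_k^N=\sum_j\kappa(g_{kj},f_j),\qquad 1\le k\le m.$$
By applying the Reynolds operator in each degree we may assume that the $g_{kj}$ are
$\Aut(\fg)$-invariant.

The graded $A$-module $(\CC[V]\otimes\fg)^{\Aut(\fg)}$ is finitely generated; let
$v_l$ be finitely many homogeneous generators. Since $A$ is noetherian, the submodule
generated by the homogeneous Lie polynomials of degree at least $2$ is generated by
finitely many of them, say $w_i$. Working degree by degree we may write
$f_j=\sum_ia_{ji}w_i$ and $g_{kj}=\sum_lc_{kjl}v_l$, where $a_{ji}$ and $c_{kjl}$ lie
in the completion $\widehat A$ of $A$ at the origin. Then
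\begin{equation}\label{artin}
\phi_k^N=\sum_{i,j,l}\kappa(v_l,w_i)\,c_{kjl}\,a_{ji},\qquad 1\le k\le m.
\end{equation}
This is a finite system of polynomial equations in the unknowns $a_{ji}$, $c_{kjl}$
with coefficients in $A$. By Artin's approximation theorem \cite[Theorem 1.10]{Art},
if such a system has a solution in $\widehat A$ then it has one in the henselisation of
$A$ at the origin. Let $a'_{ji}$, $c'_{kjl}$ be such a solution. Then
$f'_j:=\sum_ia'_{ji}w_i$ defines a symmetric system of $r$ equations, and
\eqref{artin} shows that all the $\phi_k$ vanish on its zero set near $0$. This
contradicts Proposition \ref{convergent}.

In general let $\fg=\bigoplus_i\fg_i$ with $\fg_i$ simple, and choose a generating
solution $x^{(i)}$ for each $\fg_i$. Let $d_i$ be the least $t$-adic valuation of
$\phi(x^{(i)})$, where $\phi$ runs over the $\Aut(\fg_i)$-invariant polynomials on
$\fg_i^n$ vanishing at the origin. It is a positive integer by Lemma \ref{stable}.
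Substituting $t^k$ for $t$ in $x^{(i)}$ gives another generating solution and
multiplies $d_i$ by $k$, so we may assume that the $d_i$ are pairwise distinct. Let
$x:=\sum_ix^{(i)}$. It is a solution, and the subalgebra that it generates maps onto
each $\fg_i\lau t$. If this subalgebra were proper then, by Goursat's lemma, there
would be an isomorphism $\fg_i\lau t\cong\fg_j\lau t$ taking $x^{(i)}$ to $x^{(j)}$
for some $i\neq j$. We could then identify $\fg_i$ with $\fg_j$, and invariant
polynomials would take the same values at $x^{(i)}$ and $x^{(j)}$. This would imply
that $d_i=d_j$. Hence $x$ is generating.
\end{proof}

\begin{cor}\label{lie}
A complex Lie algebra with $n$ generators and $r\le n-2$ relations maps onto every
complex semisimple Lie algebra.
\end{cor}

\begin{proof}
The surjections onto $\fg$ are the complex points of a closed subscheme of $U_\fg$.
It has a $\CC\lau t$-valued point by Theorem \ref{formal}, and hence a complex point
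by the Nullstellensatz.
\end{proof}

\section{Representations of groups}\label{sec_groups}

In this section $G$ is a connected semisimple group, not necessarily adjoint, and
$\fg$ is its Lie algebra. We apply Theorem \ref{formal} to the logarithms of the
relators.

\subsection{Discrete groups}
Let $G$ be defined over $\CC$.

\begin{thm}\label{discrete}
Let $\Gamma$ be a finitely generated group with $b_1(\Gamma)\ge b_2(\Gamma)+2$. Then
$\Hom(\Gamma,G)$ has an irreducible component $Y$ such that the following hold:
\begin{enumerate}
\item $Y$ contains the trivial representation;
\item $\dim Y\ge(b_1(\Gamma)-b_2(\Gamma))\dim G$;
\item the representations with Zariski dense image are dense in $Y$ for the classical
topology.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\Gamma=\mathsf F/\mathsf R$, where $\mathsf F$ is free on
$\gamma_1,\ldots,\gamma_n$. The exact sequence
$$0\rightarrow H_2(\Gamma,\ZZ)\rightarrow\mathsf R/[\mathsf F,\mathsf R]
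\rightarrow\ZZ^n\rightarrow H_1(\Gamma,\ZZ)\rightarrow0$$
shows that $(\mathsf R/[\mathsf F,\mathsf R])\otimes\QQ$ has dimension
$r:=n-b_1(\Gamma)+b_2(\Gamma)\le n-2$. Choose $w_1,\ldots,w_r\in\mathsf R$ mapping to
a basis, and let $\mathcal X\subseteq G^n=\Hom(\mathsf F,G)$ be the subvariety
defined by $w_1=\ldots=w_r=1$. It contains $\Hom(\Gamma,G)$.

Let $G_k$ be the kernel of $G(\CC\br t)\rightarrow G(\CC[t]/t^k)$. We claim that a
homomorphism $\rho:\mathsf F\rightarrow G_1$ which kills the $w_j$ also kills
$\mathsf R$. If $\rho(\mathsf R)\subseteq G_k$, then the induced homomorphism
$\mathsf R\rightarrow G_k/G_{k+1}\cong\fg$ kills $[\mathsf F,\mathsf R]$, because
$[G_1,G_k]\subseteq G_{k+1}$. It also kills the $w_j$, and its target is a
$\QQ$-vector space, so it is zero. Thus $\rho(\mathsf R)\subseteq G_{k+1}$, and the
claim follows by induction. By curve selection, every irreducible component of
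$\mathcal X$ through the trivial representation is contained in $\Hom(\Gamma,G)$, and
hence is a component of it. Such components have dimension at least $(n-r)\dim G$ by
Krull's theorem.

By the Baker--Campbell--Hausdorff formula
$f_j:=\log w_j(e^{X_1},\ldots,e^{X_n})$ is a Lie series. Let $x$ be a generating arc
with $f_j(x)=0$ for all $j$, and let $\rho(\gamma_i):=\exp(x_i)\in G_1$. Then $\rho$
is a $\CC\br t$-valued point of a component $Y$ of $\mathcal X$ through the trivial
representation. By the above, $Y$ is a component of $\Hom(\Gamma,G)$ satisfying (1)
and (2).

Let $H$ be the Zariski closure of the image of $\rho$ in $G_{\CC\lau t}$. If
$\psi\in\CC\br t\otimes\CC[G]$ vanishes on $H$, then
$\psi(\exp(sx_i))\in\CC[s]\br t$ vanishes for every integer $s$, and hence is zero.
Differentiating at $s=0$ gives $d\psi(x_i)=0$. Thus $x_i\in\Lie H$ for all $i$, and
since $x$ is generating we obtain $H=G_{\CC\lau t}$.

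Write $\CC[G]$ as a countable increasing union of finite dimensional subspaces $M_k$.
Let $Y_k\subseteq Y$ be the Zariski open subscheme whose points $y$, with values in a
field $K$, are those for which evaluation on $y(\Gamma)$ is injective on
$M_k\otimes K$. It is non-empty, as it contains $\rho\in Y(\CC\lau t)$. Every complex
point of $\bigcap_kY_k$ has Zariski dense image, and these points are dense in $Y$ by
Baire's theorem.
\end{proof}

Following \cite[Definition 1.1]{LLM1}, we say that $\Gamma$ is \emph{saturated with
finite quotients of type $\Phi$} if it satisfies the conclusion of Corollary
\ref{intro_simple} for $\Phi$.

\begin{cor}\label{saturated}
A finitely presented group $\Gamma$ with $b_1(\Gamma)\ge b_2(\Gamma)+2$ is saturated
with finite quotients of every type $\Phi$.
\end{cor}

\begin{proof}
Let $G$ be the adjoint group of type $\Phi$. By \cite[Theorem 4.1]{LLM1}, a finitely
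presented group is saturated with finite quotients of type $\Phi$ if and only if it
has a Zariski dense representation into $G$ which is not locally rigid. The component
$Y$ in Theorem \ref{discrete} has dimension greater than $\dim G$, so none of its
points is locally rigid.
\end{proof}

\subsection{Pro-$p$ groups}
Let $G$ be defined over a finite extension $L$ of $\QQ_p$. We fix a closed embedding
$G\subseteq\GL_N$ over $L$, and an embedding of abstract fields
$L\hookrightarrow\CC$.

\begin{thm}\label{pro_p}
Let $\Gamma$ be a pro-$p$ group with generators $\gamma_1,\ldots,\gamma_n$ and
relations $w_1,\ldots,w_r$, where $r\le n-2$. Then there are a finite extension $L'$
of $L$ and a continuous representation $\Gamma\rightarrow G(L')$ with Zariski dense
image.
\end{thm}

\begin{proof}
Let $\mathcal R$ be the $p$-adic completion of the free associative $\ZZ_p$-algebra
on $X_1,\ldots,X_n$. The maps $\exp$ and $\log$ are mutually inverse bijections
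between $p^2\mathcal R$ and $1+p^2\mathcal R$. The group $1+p^2\mathcal R$ is an
inverse limit of nilpotent groups of finite $p$-power exponent, whose finitely
generated subgroups are finite $p$-groups. Hence $\gamma_i\mapsto\exp(p^2X_i)$
extends to a continuous homomorphism $\theta$ from the free pro-$p$ group to
$1+p^2\mathcal R$. Let $f_j:=\log\theta(w_j)\in\mathcal R$. If $w$ is an abstract
word then the homogeneous components of $\log\theta(w)$ are Lie polynomials over
$\QQ_p$. By continuity the same holds for $f_j$, so $f_j$ is a Lie series.

Let $\mathcal A$ be the Tate algebra over $L$ of the closed polydisc in $\fg^n$
defined by the lattice $(\fg\cap M_N(\OO_L))^n$. The series $f_j$ converge on this
polydisc; let $\mathcal I\subseteq\mathcal A$ be the ideal generated by their
coordinates. Theorem \ref{formal}, applied to $\fg\otimes_L\CC$, gives a generating
arc on which the $f_j$ vanish. Choose Lie monomials whose values on this arc form a
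basis, and let $\delta\in L[\fg^n]$ be their determinant with respect to a basis of
$\fg$. Substituting the arc into formal power series defines a ring homomorphism
$\mathcal A\rightarrow\CC\br t$ which kills $\mathcal I$ but not $\delta$. So
$\delta$ is not nilpotent in the affinoid algebra $\mathcal A/\mathcal I$. Affinoid
algebras are Jacobson, and their residue fields at maximal ideals are finite over
$L$. Hence there are a finite extension $L'$ and elements
$y_1,\ldots,y_n\in\fg_{L'}\cap M_N(\OO_{L'})$ such that $f_j(y)=0$ for all $j$ and
$\delta(y)\neq0$. In particular, the $y_i$ generate $\fg_{L'}$.

Composing $\theta$ with evaluation at $y$ gives a continuous homomorphism $\rho$ from
the free pro-$p$ group to $\GL_N(\OO_{L'})$. It takes values in $G(L')$, since
$\rho(\gamma_i)=\exp(p^2y_i)\in G(L')$. It factors through $\Gamma$, since
$\rho(w_j)=\exp(f_j(y))=1$. Its image contains $\exp(sp^2y_i)$ for all $s\in\ZZ_p$.
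Thus the Lie algebra of the Zariski closure of the image contains every $y_i$, and so
this closure is $G_{L'}$.
\end{proof}

\begin{cor}\label{galois}
Let $F$ be a number field with $r_1$ real and $r_2$ complex places, and let $S$ be a
set of places above $p$ with $\sum_{v\in S}[F_v:\QQ_p]>r_1+r_2$. Let $\Gamma$ be the
Galois group of the maximal pro-$p$ extension of $F$ which is unramified at all
finite places outside $S$. Then $\Gamma$ has a continuous representation into $G(L')$
with Zariski dense image, for some finite extension $L'$ of $L$.
\end{cor}

\begin{proof}
The group $\Gamma$ has a presentation with $n=\dim H^1(\Gamma,\FF_p)$ generators and
$r=\dim H^2(\Gamma,\FF_p)$ relations. Since $S$ is non-empty, the formulae of
Shafarevich and Koch \cite[Theorem 10.7.7]{NSW} show that these numbers are finite
and satisfy
$$n-r\ge1+\sum_{v\in S}[F_v:\QQ_p]-(r_1+r_2)\ge2.$$
So we may apply Theorem \ref{pro_p}.
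\end{proof}

\end{document}
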